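\documentclass[reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\gen}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[Abelian maps and the isomorphism problem]{Abelian maps, bi-skew braces, and the integral isomorphism problem for groups of odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p<q$ be primes. We construct non-isomorphic groups $G$ and $H$, of order $p^aq^{17}$ and derived length three, whose integral group rings are isomorphic. Taking $p$ odd gives a negative answer to the isomorphism problem for integral group rings of groups of odd order. The groups $G$ and $H$ are the two groups of a bi-skew brace, which comes from an abelian map whose values are units of $\Z[1/q]G$. The proof is elementary.
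\end{abstract}

\maketitle

\section{Introduction}

Let $G$ and $H$ be finite groups. The {\it isomorphism problem}, which goes back to Higman's thesis \cite{Hig40}, asks whether $\Z G\cong\Z H$ implies $G\cong H$. Whitcomb \cite{Whi68} proved that it does when $G$ is metabelian, and Roggenkamp and Scott \cite{RS87} proved that it does when $G$ is nilpotent. In \cite{Her01} Hertweck gave a counterexample, of order $2^{21}\cdot 97^{28}$ and derived length four. Developing an idea of Mazur \cite{Maz95}, he starts from a non-inner automorphism of a finite group which is induced by a unit of the integral group ring. By a theorem of Krempa (see \cite{JM87}), a group of odd order has no such automorphism. The isomorphism problem for groups of odd order has remained open: see the survey \cite{MdR19}.

Here we settle that problem. We prove that {\it for any two distinct primes there are non-isomorphic groups of derived length three, with order divisible by those primes only, whose integral group rings are isomorphic}. In particular there are counterexamples of odd order, and indeed of order prime to any given positive integer. We know of no earlier counterexample of derived length three, of either parity. By the results of Whitcomb and of Roggenkamp and Scott, neither the derived length nor the number of primes can be lowered.

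Our starting point is a construction from Hopf-Galois theory. Koch \cite{Koc21} shows that an endomorphism $\psi$ with abelian image gives a second group operation $g\circ h=g\psi(g^{-1})h\psi(g)$. We let $\psi$ take its values among the units of $\Z[1/q]G$ which normalize $G$. The elements $g\psi(g^{-1})$ then form a second group basis of $\Z[1/q]G$, isomorphic to $(G,\circ)$. Under suitable hypotheses the two bases span conjugate rings over $\Z[1/p]$. When $q$ is odd the conjugating unit is a product of unipotent elements, and this lets us remove both denominators. The values of $\psi$ need not lie in $\Z G$, so Krempa's theorem is no obstacle.

Several other ingredients have earlier sources. The strategy of regluing two quotients of a group along a class-preserving automorphism, and of comparing the group rings one prime at a time, is due to Roggenkamp and Scott and to Kimmerle and Roggenkamp; see \cite{Sco92,KR93}. Versions of the problem over semilocal and other coefficient rings are studied in \cite{RZ95,Her04}. Like Hertweck's groups, ours have a normal Sylow subgroup of class two, and units built from idempotents which the group permutes also occur in \cite{Her01}. Our class-preserving automorphisms are variants of Burnside's \cite{Bur13}.

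Section \ref{back} collects the background. In theorem \ref{crit} we give conditions under which an abelian map leaves the integral group ring unchanged. Section \ref{groups} constructs groups satisfying these conditions and states the main result, theorem \ref{main}. Its proof is completed in section \ref{noniso}, where we show that the two groups are not isomorphic. We finish with some consequences and a numerical example.

Throughout, $q$ is an odd prime and $p$ is a prime with $p\not\equiv 0,1\pmod q$. Any two primes $p<q$ satisfy these conditions. Characters are complex characters, and a linear character of a group is extended linearly to its rational group algebra.

\section{Background}\label{back}

We recall the construction from \cite{Koc21}, together with some standard facts on idempotents and units.

\subsection{Abelian maps and bi-skew braces}\label{ab}
A {\it skew left brace} \cite{GV17} is a set with two group operations $\cdot$ and $\circ$ such that $x\circ(yz)=(x\circ y)x^{-1}(x\circ z)$. It is {\it bi-skew} \cite{Chi19} if this also holds with the roles of the operations exchanged.

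An {\it abelian map} on a finite group $\Gamma$ is an endomorphism $\psi$ with abelian image. By \cite[\S5]{Koc21}, the operation
\begin{equation}\label{circ}
g\circ h=g\psi(g^{-1})h\psi(g)
\end{equation}
makes $(\Gamma,\cdot,\circ)$ a bi-skew brace. Put $\phi(g)=g\psi(g^{-1})$. Since $\psi(g\circ h)=\psi(g)\psi(h)$, we have
\begin{equation}\label{phi}
\phi(g\circ h)=\phi(g)\phi(h).
\end{equation}
A subgroup $G\le\Gamma$ which is normalized by $\psi(\Gamma)$ is closed under $\circ$, so $(G,\cdot,\circ)$ is again a bi-skew brace. Notice that $\phi(G)$ need not be contained in $G$.

\subsection{Idempotents}\label{idem}
Let $X$ be a finite group. The primitive central idempotents of $\Q X$ are orthogonal, have sum $1$, and lie in $\Z[1/|X|]X$. They correspond to the Galois conjugacy classes of irreducible characters of $X$, compatibly with automorphisms of $X$. The trivial character corresponds to $e_X=|X|^{-1}\sum_{x\in X}x$.

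If $X$ is a $p$-group then the size of each Galois class divides $|X|(p-1)$. If $X$ is an elementary abelian $q$-group then each class has size $1$ or $q-1$. In both cases the size is prime to $q$. Hence, for such $X$, an automorphism of $q$-power order which fixes a primitive central idempotent also fixes a character in the corresponding class.

\subsection{Elementary units}
Call a unit of a ring {\it elementary} if it is a product of elements $1+x$ of the ring with $x^2=0$. The following is a form of Whitehead's lemma.

\begin{lemma}\label{white}
Let $e,e'$ be orthogonal idempotents in a ring. Let $g,s$ be units such that $ge'g^{-1}=e$ and $s$ commutes with $e$, $e'$ and $g$. Then $1-e-e'+se+s^{-1}e'$ is elementary.
\end{lemma}

\begin{proof}
Let $x$ be any unit with $xe'x^{-1}=e$. Then $xe'=exe'$ and $x^{-1}e=e'x^{-1}e$ have square zero, so
\[w(x):=(1+xe')(1-x^{-1}e)(1+xe')=1-e-e'+xe'-x^{-1}e\]
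is elementary. Multiplying out gives $w(sg)w(-g)=1-e-e'+se+s^{-1}e'$.
\end{proof}

The next lemma is an easy special case of strong approximation.

\begin{lemma}\label{split}
Let $G$ be a finite group, and let $u$ be an elementary unit of $\Z[1/pq]G$. Then there is a unit $v$ of $\Z[1/q]G$ such that $u^{-1}v$ is a unit of $\Z[1/p]G$.
\end{lemma}

\begin{proof}
Write $u=(1+x_1)\cdots(1+x_n)$ with $x_i^2=0$. For a central indeterminate $T$, let $u(T)=(1+Tx_1)\cdots(1+Tx_n)$. This is a unit of the polynomial ring over $\Z[1/pq]G$, with $u(0)=1$ and $u(1)=u$. So there are polynomials $f_{\pm},h_{\pm}$ over $\Z[1/pq]G$ with
\[u(T)^{\pm1}=1+Tf_{\pm}(T),\qquad \big(u^{-1}u(T)\big)^{\pm1}=1+(T-1)h_{\pm}(T).\]
Choose $k$ so that all their coefficients lie in $(pq)^{-k}\Z G$. Choose an integer $m$ with $m\equiv0\pmod{p^k}$ and $m\equiv1\pmod{q^k}$, and let $v=u(m)$. Then $v^{\pm1}\in\Z[1/q]G$ and $(u^{-1}v)^{\pm1}\in\Z[1/p]G$.
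\end{proof}

\section{Abelian Maps and Group Rings}

In this section $G=N\rtimes P$, where $N$ is a finite $p$-group and $P$ is a finite $q$-group. We fix a surjective homomorphism $\nu:G\to\Z/q\Z$. Its kernel $G_0$ contains $N$. We also fix an elementary abelian normal subgroup $A$ of $P$ with $A\le G_0$, and an element $c\in A$.

\begin{theorem}\label{crit}
Let $t\in\Z[1/q]A$, and suppose that:
\begin{enumerate}
\item $t^q=1$, $t$ commutes with $P$, and $tnt^{-1}=cnc^{-1}$ for all $n\in N$;
\item no $g\in P$ with $\nu(g)\ne0$ fixes a nontrivial irreducible character of $N$;
\item if some $g\in P$ with $\nu(g)\ne0$ fixes a linear character $\xi$ of $A$, then $\xi(t)=1$.
\end{enumerate}
Let $\psi(g)=t^{-\nu(g)}$ and define $\circ$ by \eqref{circ}. Then $(G,\cdot,\circ)$ is a bi-skew brace, and $H=(G,\circ)$ satisfies $\Z H\cong\Z G$.
\end{theorem}

\begin{proof}
By (1), $t$ normalizes $G$, so $\Gamma=G\gen t$ is a finite group of units of $\Z[1/q]G$. Each element of $\Gamma$ is supported on a single coset of $G_0$. Thus $\nu$ extends to a homomorphism on $\Gamma$ with $\nu(t)=0$, and $\psi$ extends to an abelian map on $\Gamma$. By section \ref{ab}, $(G,\cdot,\circ)$ is a bi-skew brace and $\phi(g)=gt^{\nu(g)}$ defines a homomorphism $H\to\Gamma$.

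For a subring $R\subseteq\Q$, let $\Lambda_R$ be the $R$-span of $\phi(G)$ in $\Q G$. Since $t$ is a unit of $\Z[1/q]G_0$, the sets $gG_0$ and $\phi(gG_0)=gG_0t^{\nu(g)}$ have the same span over $\Z[1/q]$. Hence
\begin{equation}\label{awayq}
\Lambda_{\Z[1/q]}=\Z[1/q]G.
\end{equation}
In particular the $|G|$ elements $\phi(g)$ form a basis of $\Q G$, and $\Lambda_{\Z}\cong\Z H$. We will show that $\Lambda_\Z$ is conjugate to $\Z G$.

We begin by finding idempotents which $P$ permutes cyclically. The group $P$ acts by conjugation on the primitive central idempotents of $\Q N$ other than $e_N$. By (2) and section \ref{idem}, all stabilizers lie in $G_0$. Choose a representative $\varepsilon$ of each orbit, and give $g\varepsilon g^{-1}$ the label $\nu(g)$; this is well defined. For $i\in\Z/q\Z$ let $a_i\in\Z[1/p]N$ be the sum of the idempotents with label $i$. Then
\[\sum_i a_i=1-e_N,\qquad ga_ig^{-1}=a_{i+\nu(g)}\quad(g\in P).\]

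Since $t$ commutes with $P$, the group $P$ also acts on the set of primitive idempotents $\varepsilon$ of $\Q A$ with $\varepsilon t\ne\varepsilon$. A character $\xi$ belonging to such an $\varepsilon$ is injective on the field $\varepsilon\Q A$, so $\xi(t)\ne1$. By (3) and section \ref{idem}, the stabilizers again lie in $G_0$. The same labelling gives orthogonal idempotents $b_i\in\Z[1/q]A$ with
\[\Big(1-\sum_i b_i\Big)t=1-\sum_i b_i,\qquad gb_ig^{-1}=b_{i+\nu(g)}\quad(g\in P).\]

Now let
\[e_i=a_i+e_Nb_i,\qquad e_*=1-\sum_ie_i=e_N\Big(1-\sum_i b_i\Big).\]
As $e_N$ is central in $\Q G$ and $e_Na_i=0$, these are orthogonal idempotents of $\Z[1/pq]G$, and they commute with $N$. They also commute with $t$, because $ta_it^{-1}=ca_ic^{-1}=a_i$. Furthermore $e_*t=e_*$, and $ge_ig^{-1}=e_{i+\nu(g)}$ for $g\in P$. Define the unit
\[u=e_*+\sum_{i\in\Z/q\Z}e_it^i,\qquad\text{with}\quad u^{-1}=e_*+\sum_{i\in\Z/q\Z}e_it^{-i}.\]

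For $g\in P$ we have $gug^{-1}=e_*+\sum_ie_{i+\nu(g)}t^i=t^{-\nu(g)}u$, and therefore $ugu^{-1}=gt^{\nu(g)}=\phi(g)$. For $n\in N$, using $e_Nn=e_N$, we get
\[u^{\pm1}nu^{\mp1}=e_*n+\sum_ie_i\,c^{\pm i}nc^{\mp i}=e_N+\sum_ia_i\,c^{\pm i}nc^{\mp i}\in\Z[1/p]N.\]
Thus $u$ normalizes $\Z[1/p]N$. Since $\phi(ng)=n\phi(g)$ for $n\in N$ and $g\in P$, it follows that
\begin{equation}\label{awayp}
u\,(\Z[1/p]G)\,u^{-1}=\sum_{g\in P}(\Z[1/p]N)\,\phi(g)=\Lambda_{\Z[1/p]}.
\end{equation}

It remains to combine \eqref{awayq} and \eqref{awayp}. Because $q$ is odd,
\begin{equation}\label{pair}
u=\prod_{i=1}^{(q-1)/2}\big(1-e_i-e_{-i}+t^ie_i+t^{-i}e_{-i}\big).
\end{equation}
Lemma \ref{white} applies to the $i$th factor, with $s=t^i$ and any $g\in P$ such that $\nu(g)=2i$. So $u$ is an elementary unit of $\Z[1/pq]G$. Let $v$ be as in lemma \ref{split}. Then
\[v(\Z[1/q]G)v^{-1}=\Z[1/q]G=\Lambda_{\Z[1/q]},\qquad v(\Z[1/p]G)v^{-1}=u(\Z[1/p]G)u^{-1}=\Lambda_{\Z[1/p]}.\]
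Both $G$ and $\phi(G)$ are bases of $\Q G$, and $\Z[1/p]\cap\Z[1/q]=\Z$. Intersecting gives $v(\Z G)v^{-1}=\Lambda_\Z\cong\Z H$.
\end{proof}

\begin{remark}\label{twist}
The group $H$ can be described without reference to $t$. The operations $\cdot$ and $\circ$ agree on $N$, and they agree on $P$. For $n\in N$ and $g\in P$ we have $n\circ g=ng$ and $g\circ n=gc^{\nu(g)}nc^{-\nu(g)}$. So $H$ is the semidirect product of $N$ and $P$ in which $g\in P$ acts on $N$ as $gc^{\nu(g)}$ does in $G$.
\end{remark}

\begin{remark}
If $t\in A$ then $\phi$ is an isomorphism $H\to G$. We therefore need an element $c$ whose action on $N$ is induced by a central unit of $\Z[1/q]P$ which is not a group element.
\end{remark}

\section{A Family of Groups}\label{groups}

We now construct groups to which theorem \ref{crit} applies.

\subsection{The group $P$}
Let $E$ be the field with $q^2$ elements. For $x\in E$ write $\overline x=x^q$ and $\Tr(x)=x+\overline x\in\Z/q\Z$. Let $U$ be the group of matrices
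\[[a,b,d]=\begin{pmatrix}1&a&d\\0&1&b\\0&0&1\end{pmatrix},\qquad a,b,d\in E.\]
It has exponent $q$. Let $U$ act on the additive group $A=E^5$ by
\begin{equation}\label{act}
[a,b,d](z,y_1,x_1,y_2,x_2)=\big(z+ay_1+dx_1+\overline{ay_2+dx_2},\;y_1+bx_1,\;x_1,\;y_2+bx_2,\;x_2\big).
\end{equation}
This is an action: it is the quotient of two copies of the natural module, with coordinates $(z_1,y_1,x_1)$ and $(z_2,y_2,x_2)$, obtained by setting $z=z_1+\overline{z_2}$. Define
\[\widehat U=\{([a,b,d],j)\in U\times\Z/q^2\Z:\ j\equiv\Tr(b)\bmod q\},\qquad P=A\rtimes\widehat U,\]
where $\widehat U$ acts through $U$. Then $|P|=q^{10}\cdot q^7=q^{17}$. We write a typical element of $P$ as
\begin{equation}\label{elt}
g=(z,y_1,x_1,y_2,x_2)\cdot([a,b,d],j),
\end{equation}
and we put $\nu(g)=j\bmod q=\Tr(b)$. This is a surjective homomorphism $P\to\Z/q\Z$ which vanishes on $A$. Inside $A$ we single out
\[c=(0,0,0,1,0),\qquad Z=\{(z,0,0,0,0):z\in E\},\qquad K=\{(z,y_1,x_1,0,0):z,y_1,x_1\in E\}.\]
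The subgroup $Z$ is central in $P$, and $K$ is normal. Finally, let $S=K\rtimes\widehat U\le P$.

\subsection{The group $N$}
Let $\Omega=E^2$, identified with $A/K$. The group $P$ acts transitively on $\Omega$, with $A$ acting by translations and $\widehat U$ linearly. For $g$ as in \eqref{elt},
\[g(y,x)=(y+bx+y_2,\;x+x_2).\]
Since $q$ is odd, $g^q$ acts trivially on $\Omega$. By a {\it line} we will always mean one of the sets $\ell_x=E\times\{x\}$. The lines are permuted transitively by $P$. The stabilizer of the point $(0,0)$ is $S$, and $S$ fixes every point of $\ell_0$. We also let $P$ act on the set $U$, with $g$ acting as left multiplication by $[a,b,d]$.

Let $F$ be a finite field of characteristic $p$ containing an element $\omega$ of multiplicative order $q^2$. Let $N$ be the set of quadruples $(f_1,f_2,f_3,f_4)$ of functions
\[f_1,f_2,f_3:\Omega\to F,\qquad f_4:U\to F,\]
such that $f_1$ is constant on each line. With sums and products of functions taken pointwise, $N$ is a $p$-group under
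\[(f_1,f_2,f_3,f_4)(f_1',f_2',f_3',f_4')=(f_1+f_1',\;f_2+f_2',\;f_3+f_3'+f_1f_2',\;f_4+f_4').\]
For a function $f$ on $\Omega$ or $U$, let $gf$ be the function $x\mapsto f(g^{-1}x)$. Then $P$ acts on $N$ by automorphisms, with $g$ as in \eqref{elt} acting by
\begin{equation}\label{actN}
(f_1,f_2,f_3,f_4)\mapsto(\omega^j\,gf_1,\;\omega^j\,gf_2,\;\omega^{2j}\,gf_3,\;\omega^{2j}\,gf_4).
\end{equation}
An element acts trivially on $N$ if and only if $j=0$ and it acts trivially on both $U$ and $\Omega$. So the kernel of this action is $K$.

Let $G=N\rtimes P$, and extend $\nu$ to $G$ by $\nu(N)=0$. The element $c$ is central in $P$ modulo $K$. We can therefore form a second semidirect product $H$ of $N$ and $P$, in which $g\in P$ acts on $N$ as $gc^{\nu(g)}$ does in $G$. We can now state the main result.

\begin{theorem}\label{main}
The groups $G$ and $H$ have order $q^{17}|F|^{q^2(q^2+1)^2}$ and derived length three, and they are the two groups of a bi-skew brace. We have $\Z G\cong\Z H$, but $G\not\cong H$.
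\end{theorem}

We prove the isomorphism of rings here, and the remaining assertions in section \ref{noniso}.

\subsection{The abelian map}
Identify $Z$ with $E$. The primitive idempotents of $\Q Z$ are indexed by the kernels $Y$ of the linear characters of $Z$. These are $Y=Z$ and the subgroups $Y=\{z:\Tr(\alpha z)=0\}$ with $\alpha\in E^\times$. The idempotent $\varepsilon_Y$ lies in $\Z[1/q]Z$, and multiplication by an element of $Y$ fixes it. Since $Z\le K$, the group $Z$ is central in $G$, so $\varepsilon_Y$ is central in $\Q G$.

For each $Y$ there is a $\mu_Y\in E$ such that
\[\mu_Ys+\overline s\in Y\quad\text{for all }s\in E.\]
Indeed, take $\mu_Z=0$. In the other cases take $\mu_Y=-\overline\alpha/\alpha$, and use $\Tr(\alpha\overline s)=\Tr(\overline\alpha s)$. Define a homomorphism $m_Y:E^2\to A$ by
\[m_Y(y,x)=(0,\mu_Yy,\mu_Yx,y,x).\]
Taking $s=ay+dx$, formula \eqref{act} gives
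\begin{equation}\label{mY}
[a,b,d]\,m_Y(y,x)\equiv m_Y(y+bx,x)\pmod Y.
\end{equation}
Let $c_Y=m_Y(1,0)\in A$. In the group ring $\Z[1/q]A$, define
\[t=\sum_Y\varepsilon_Yc_Y.\]

\begin{proposition}\label{rings}
The element $t$ satisfies the hypotheses of theorem \ref{crit}. Hence $G$ and $H$ are the two groups of a bi-skew brace, and $\Z G\cong\Z H$.
\end{proposition}

\begin{proof}
We start with (1). Each $c_Y$ has order $q$, so $t^q=\sum_Y\varepsilon_Y=1$. By \eqref{mY}, $c_Y$ is central in $P$ modulo $Y$, so $\varepsilon_Yc_Y$ commutes with $P$. Finally $c_Y\equiv c\pmod K$, so every $c_Y$ acts on $N$ as $c$ does. Hence so does $t$.

For (2), let $g$ be as in \eqref{elt} with $\nu(g)\ne0$, and suppose that $g$ fixes an irreducible character $\chi$ of $N$. Then $\theta=\omega^{qj}$ has order $q$, so $\theta\neq 1$ and $\theta^2\ne1$. Let $W$ be the central subgroup of $N$ given by $f_1=f_2=0$. Both $W$ and $N/W$ are vector spaces over $F$. Since $g^q$ acts trivially on $\Omega$ and on $U$, it acts on $W$ as the scalar $\theta^2$ and on $N/W$ as the scalar $\theta$.

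If a linear character of an $F$-vector space is fixed by a scalar $\lambda\ne1$ then it is trivial, because multiplication by $\lambda-1$ is surjective. The restriction of $\chi$ to $W$ is a multiple of a linear character fixed by $g^q$, so $W\le\ker\chi$. Thus $\chi$ is a linear character of $N/W$ fixed by $g^q$, and $\chi$ is trivial.

For (3), suppose that $g$ fixes a linear character $\xi$ of $A$ and that $\nu(g)=\Tr(b)\ne0$. Then $b\ne0$. Let $Y=Z\cap\ker\xi$, so that $\xi(t)=\xi(c_Y)$. By \eqref{mY},
\[\xi\big(m_Y(0,b^{-1})\big)=\xi\big(m_Y(1,b^{-1})\big)=\xi(c_Y)\,\xi\big(m_Y(0,b^{-1})\big).\]
Hence $\xi(t)=1$. The last assertion now follows from theorem \ref{crit} and remark \ref{twist}.
\end{proof}

\section{Distinguishing the Two Groups}\label{noniso}

We will show that the conjugacy class of $S$ in $P$ can be recovered from the action of $P$ on $N$. In $H$ the role of $S$ is played by
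\[S'=\{g\in P:gc^{\nu(g)}\in S\}.\]
Since $g\mapsto gc^{\nu(g)}$ induces an automorphism of $P/K$, the set $S'$ is a subgroup of $P$ containing $K$, and $|S'|=|S|$. By definition $K$ has a complement in $S$. This is where the two subgroups differ.

\begin{lemma}\label{nonsplit}
The subgroup $K$ has no complement in $S'$.
\end{lemma}

\begin{proof}
We have $S'\cap A=K$ and $|S'/K|=|\widehat U|$. So a complement has the form $\{\delta(h)h:h\in\widehat U\}$, where $\delta:\widehat U\to A$ satisfies $\delta(hh')=\delta(h)+h\delta(h')$. The condition $\delta(h)h\in S'$ says that
\[\delta(h)=(\delta_1(h),\delta_2(h),\delta_3(h),-\nu(h),0)\]
for some functions $\delta_i:\widehat U\to E$. By \eqref{act}, $\delta_3$ is a homomorphism, and for $h=([a,b,d],j)$ we have
\begin{equation}\label{cocycle}
\delta_1(hh')=\delta_1(h)+\delta_1(h')+a\delta_2(h')+d\delta_3(h')-\overline a\,\nu(h').
\end{equation}

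Let $r_a=([a,0,0],0)$ and $z_d=([0,0,d],0)$, and for each $b$ choose $s_b\in\widehat U$ lying over $[0,b,0]$. Then
\[r_as_b=z_{ab}s_br_a.\]
In particular each $z_d$ is a commutator, so $\delta_3(z_d)=0$. Now \eqref{cocycle} shows that $d\mapsto\delta_1(z_d)$ is additive. Every additive map $E\to E$ has the form $d\mapsto\alpha d+\beta\overline d$ for unique $\alpha,\beta\in E$, so we may write $\delta_1(z_d)=\alpha d+\beta\overline d$. By \eqref{cocycle} again,
\begin{align*}
\delta_1(r_as_b)&=\delta_1(r_a)+\delta_1(s_b)+a\delta_2(s_b)-\overline a\Tr(b),\\
\delta_1(z_{ab}s_br_a)&=\delta_1(z_{ab})+\delta_1(s_b)+\delta_1(r_a)+ab\big(\delta_3(s_b)+\delta_3(r_a)\big).
\end{align*}
These are equal, so for all $a,b\in E$,
\[\alpha ab+\beta\overline a\overline b+ab\,\delta_3(r_a)=a\big(\delta_2(s_b)-b\delta_3(s_b)\big)-\overline a\Tr(b).\]
Replacing $a$ by $-a$ leaves $ab\,\delta_3(r_a)$ unchanged and changes the sign of every other term. As $q$ is odd, $ab\,\delta_3(r_a)=0$. For fixed $b$ we can now compare coefficients of $\overline a$, which gives
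\[\beta\overline b=-\Tr(b)\quad\text{for all }b\in E.\]
A nonzero $b$ of trace zero shows that $\beta=0$. Then $b=1$ gives $2=0$ in $E$, a contradiction.
\end{proof}

Call $n=(f_1,f_2,f_3,f_4)\in N$ {\it pure} if $f_1\ne0$ and there is a line outside which both $f_1$ and $f_2$ vanish. Let $V$ be the abelian normal subgroup of $N$ given by $f_1=0$. We write $C_N(n)$ for the centralizer of $n$ in $N$.

\begin{lemma}\label{pure}
Every automorphism of $N$ takes pure elements to pure elements.
\end{lemma}

\begin{proof}
The elements $n=(f_1,f_2,f_3,f_4)$ and $n'=(f_1',f_2',f_3',f_4')$ commute if and only if
\begin{equation}\label{comm}
f_1f_2'=f_1'f_2.
\end{equation}
Fix $n$, and regard \eqref{comm} as a system of $F$-linear equations in $(f_1',f_2')$. If its rank is $\rho(n)$ then $|N:C_N(n)|=|F|^{\rho(n)}$, so automorphisms of $N$ preserve $\rho$.

The system is a direct sum of systems, one for each line $\ell$. The system for $\ell$ has rank $q^2$ if $f_1|_\ell\ne0$, rank $1$ if $f_1|_\ell=0$ and $f_2|_\ell\ne0$, and rank $0$ otherwise. It follows that $V$ is the subgroup generated by the elements with $\rho(n)\le1$, so $V$ is characteristic. It also follows that the pure elements are exactly the $n\notin V$ with $\rho(n)=q^2$.
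\end{proof}

\begin{lemma}\label{norm}
Let $P$ act on $N$ by \eqref{actN}. If $n$ is pure, then the normalizer of $C_N(n)$ in $P$ contains a conjugate of $S$. There is a pure element $n_0$ for which this normalizer equals $S$.
\end{lemma}

\begin{proof}
Let $n$ be pure, with line $\ell$. Let $\lambda\ne0$ be the value of $f_1$ on $\ell$, and let $f=\lambda^{-1}f_2$. By \eqref{comm},
\[C_N(n)=\{(f_1',f_2',f_3',f_4'):f_2'=f_1'f\text{ on }\ell\}.\]
This subgroup depends only on the pair $(\ell,f)$, and it determines that pair. Indeed, $\ell$ is the set of common zeros of the functions $f_2'$ occurring in $C_N(n)\cap V$. The function $f$, which vanishes outside $\ell$, can then be read off from any element of $C_N(n)$ with $f_1'=1$.

By \eqref{actN}, an element $g\in P$ takes $n$ to a pure element with pair $(g\ell,gf)$, since the scalars $\omega^j$ cancel. So the normalizer of $C_N(n)$ in $P$ is the stabilizer of $(\ell,f)$. It contains the pointwise stabilizer of $\ell$, which is a conjugate of $S$. It equals $S$ when $\ell=\ell_0$ and $f$ is the characteristic function of the point $(0,0)$.
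\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
We have $|N|=|F|^{q^2+2q^4+q^6}$, which gives the order. In view of proposition \ref{rings}, it remains to show that $G\not\cong H$ and to find the derived lengths.

Suppose that $\Theta:H\to G$ is an isomorphism. In both groups $N$ is the normal Sylow $p$-subgroup and $P$ is a Sylow $q$-subgroup. So $\Theta(N)=N$, and after composing with an inner automorphism we may assume that $\Theta(P)=P$. The centralizer of $N$ in $P$ is $K$ in $G$. It is also $K$ in $H$, because $gc^{\nu(g)}\in K$ forces $\nu(g)=0$. Hence $\Theta(K)=K$.

Let $n_0$ be as in lemma \ref{norm}. In $H$, the normalizer of $C_N(n_0)$ in $P$ is $S'$. Therefore, in $G$, the normalizer of $C_N(\Theta(n_0))$ in $P$ is $\Theta(S')$. By lemma \ref{pure} the element $\Theta(n_0)$ is pure, so $\Theta(S')$ contains $gSg^{-1}$ for some $g\in P$. As $|S'|=|S|$, we get $\Theta(S')=gSg^{-1}$. Now $g\widehat Ug^{-1}$ is a complement to $K$ in this group, and its preimage under $\Theta$ is a complement to $K$ in $S'$. This contradicts lemma \ref{nonsplit}. Thus $G\not\cong H$.

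Finally, in the notation of \eqref{elt}, the map $g\mapsto(x_1,x_2,a,b,j)$ is a homomorphism from $P$ to an abelian group. Its kernel $P_1$ is abelian by \eqref{act}. The elements of $P_1$ have $j=0$ and fix each line as a set, so $P_1$ centralizes $N/V$ in both $G$ and $H$. In each group, then,
\[1\le V\le NP_1\le NP\]
is a normal series with abelian factors, and the derived length is at most three. Neither group is metabelian, since by \cite{Whi68} a finite metabelian group is determined by its integral group ring.
\end{proof}

\section{Consequences and an Example}

Direct products give arbitrarily large families without introducing new primes.

\begin{corollary}\label{many}
Let $k\ge1$. For any two distinct primes there are $k+1$ pairwise non-isomorphic groups of derived length three, with order divisible by those primes only, whose integral group rings are all isomorphic. In particular, the isomorphism problem has a negative answer for groups of odd order.
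\end{corollary}

\begin{proof}
Call the primes $p<q$, and let $G$ and $H$ be as in theorem \ref{main}. The integral group ring of a direct product is the tensor product of the group rings of the factors. So the groups $G^i\times H^{k-i}$, for $0\le i\le k$, have isomorphic integral group rings. By the Krull-Remak-Schmidt theorem, some indecomposable group occurs with different multiplicities as a direct factor of $G$ and of $H$. Its multiplicity in $G^i\times H^{k-i}$ determines $i$.
\end{proof}

By extension of scalars, these groups have isomorphic group rings over every commutative ring.

\begin{remark}
The construction can also be read in the original setting of \cite{Koc21}. The permutations $\eta_g:h\mapsto g\circ h$ of $G$ form a regular subgroup isomorphic to $H$. Conjugation by left translation by $k\in G$ takes $\eta_g$ to $\eta_{kg\psi(g^{-1})k^{-1}\psi(g)}$, so this subgroup is $G$-stable. By the Greither-Pareigis correspondence \cite{GP87}, every Galois extension with group $G$ has a Hopf-Galois structure of type $H$. Thus the type of a Hopf-Galois structure can differ from the Galois group and still have the same integral group ring.
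\end{remark}

\begin{example}
Let $q=3$ and $p=17$. Since $9$ divides $17^2-1$, we may take $|F|=17^2$. As $q^2(q^2+1)^2=900$, theorem \ref{main} gives non-isomorphic groups of order
\[3^{17}\cdot17^{1800}\]
with isomorphic integral group rings. We chose $N$ to keep the proofs short, and have not tried to minimize its order.
\end{example}

\end{document}
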